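\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Blk}{\mathsf{Blk}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bomega}{\boldsymbol{\omega}}
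\newcommand{\bsigma}{\boldsymbol{\sigma}}

\title{Calibrated Sampling for Monotone Reductions\\ and Optimal Hardness Amplification within NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far average-case hardness can be amplified inside $\NP$. Suppose that $\NP$ contains a balanced function on which every circuit of size $2^{\Omega(n)}$ errs on a $1/\poly(n)$ fraction of the inputs. We show that $\NP$ then contains a function on which every circuit of size $2^{\Omega(n)}$ errs on a $1/2-2^{-\Omega(n)}$ fraction of the inputs. This is optimal up to the constants in the exponents.

Healy, Vadhan and Viola (STOC 2004) obtained $1/2-2^{-\Omega(\sqrt n)}$ from Nisan's generator, and left the optimal bound open. Better generators later gave $1/2-2^{-n/\polylog n}$. We do not construct a better generator. Following an approach of Kacham, Pagh, Thorup and Woodruff (FOCS 2023) for streaming algorithms, we derandomize only the statistics on which the analysis depends. The proof has two steps.
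\begin{itemize}
\item The amplified function is an OR of exponentially many terms. We show that its hardness follows from the first two moments of a single term, so the terms need only be pairwise independent.
\item The first moment must be correct to exponential precision, which a sampler with polynomially many samples does not guarantee. We add to each term a monotone threshold test that makes its acceptance probability an \emph{affine} function of the sampled bits, outside an event of exponentially small probability. The first moment is then determined by the marginals of the sampler.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Average-case hardness comes in degrees. Small circuits may fail to compute a function on a $1/\poly(n)$ fraction of its inputs, or they may be unable to do noticeably better than guessing. Applications such as the Nisan--Wigderson generator~\cite{NW94} need the second kind of hardness, and \emph{hardness amplification} obtains it from the first. In classes such as $\mathsf{E}$ there is essentially no loss. Impagliazzo and Wigderson~\cite{IW97} turn a function that is mildly hard for circuits of size $2^{\Omega(n)}$ into one that such circuits predict with advantage only $2^{-\Omega(n)}$. Their construction takes parities, however, and parities are not known to preserve membership in $\NP$.

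To remain in $\NP$, one combines values of the given function $f$ by a \emph{monotone} function $\Phi$:
\[
 f'(\sigma)=\Phi\bigl(f(x_1(\sigma)),\dots,f(x_J(\sigma))\bigr).
\]
O'Donnell~\cite{OD04} showed how to analyze such constructions. By the hard-core lemma~\cite{Imp95}, a small circuit cannot tell $f$ from a function that answers with a fresh coin toss on a small part of its domain. It then suffices to show that, for a typical $\sigma$, these coin tosses leave the output of $\Phi$ almost unbiased. For a bias of $2^{-\Omega(n)}$ this requires exponentially many points.

Healy, Vadhan and Viola~\cite{HVV06} showed that exponentially many points are affordable. They take $\Phi$ to be an OR of $2^{\Theta(n)}$ terms, each depending on $\poly(n)$ points, so that a witness has to certify only one term. They generate the points from a short seed $\sigma$. Since the bias of $\Phi$ is governed by a machine that reads the points once in small space, Nisan's generator~\cite{Nis92} can be used as a black box. The machine reads $2^{\Theta(n)}$ blocks of $\Theta(n)$ bits, so the seed has $\Theta(n^2)$ bits. But the seed is the input of $f'$. In terms of its own input length $N$, the function $f'$ therefore only has the guarantee $2^{-\Omega(\sqrt N)}$. The same paper shows that a generator with optimal seed length would give $2^{-\Omega(N)}$. Later progress came from better generators~\cite{LTW07,GMRTV12}, none of which has the required linear seed.

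A similar overhead arises when Nisan's generator is used to derandomize a streaming algorithm. Kacham, Pagh, Thorup and Woodruff~\cite{KPTW23} avoid it by not fooling the algorithm as a whole. They identify the few statistics that its correctness proof uses, in one case just a mean and a variance, and fool these with a generator for much smaller space. We carry this idea over to hardness amplification and obtain a linear input length.

\subsection{Our Results}

A function is \emph{$\delta$-hard for size $s$} if every circuit of size at most $s$ errs on at least a $\delta$ fraction of its inputs. The \emph{bias} of $f$ is $|\Pr[f(\bx)=1]-1/2|$ for uniform $\bx$, and $f$ is \emph{balanced} if its bias is zero.

\begin{theorem}\label{thm:main}
The following are equivalent, where each statement is meant for all sufficiently large input lengths $n$.
\begin{enumerate}
\item Some function in $\NP$ has bias at most $2^{-\Omega(n)}$ and is $1/\poly(n)$-hard for size $2^{\Omega(n)}$.
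\item Some function in $\NP$ is $(1/2-2^{-\Omega(n)})$-hard for size $2^{\Omega(n)}$.
\end{enumerate}
\end{theorem}

In particular, the theorem applies to balanced functions, which is the setting of~\cite{HVV06,LTW07,GMRTV12}. Only the constants in the exponents can be improved. Every function has circuits of size $O(2^n)$, and by Parseval's identity it agrees with a parity or a negated parity on at least a $1/2+2^{-n/2-1}$ fraction of the inputs.

Theorem~\ref{thm:main} is the top end of a trade-off, stated formally as Theorem~\ref{thm:formal}.

\begin{theorem}[Informal]
Let $f\in\NP$ be balanced and $1/\poly(n)$-hard for size $s$, where $s$ is at least a sufficiently large polynomial in $n$. Then there is a function in $\NP$ on $O(n^2/\log s)$ bits that is $(1/2-s^{-\Omega(1)})$-hard for size $s^{\Omega(1)}$.
\end{theorem}

Some assumption on the bias is necessary for black-box amplification within $\NP$~\cite{HVV06}. It can be traded for a linear number of advice bits (Corollary~\ref{cor:advice}).

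\subsection{Previous Work}

\paragraph{Amplification within $\NP$.} Figure~\ref{fig:comparison} lists the earlier bounds. O'Donnell~\cite{OD04} introduced the use of noise-sensitive monotone functions, and in particular the combination of recursive majority with the tribes function. Healy, Vadhan and Viola~\cite{HVV06} added derandomization and nondeterminism. Lu, Tsai and Wu~\cite{LTW07} showed that a generator for combinatorial rectangles can handle the outer OR, and used the generator of Lu~\cite{Lu02}. Gopalan, Meka, Reingold, Trevisan and Vadhan~\cite{GMRTV12} constructed a rectangle generator whose seed has length $n\polylog n$ in this application; see also Gopalan and Yehudayoff~\cite{GY20}. To our knowledge, no earlier construction achieves a linear input length with exponentially small advantage.

\begin{figure}[t]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Construction} & \textbf{Outer OR derandomized by} & \textbf{Advantage on $N$ bits}\\
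\midrule
\cite{OD04} & none & $N^{-1/2+\varepsilon}$\\
\cite{HVV06} & Nisan's generator & $2^{-\Omega(N^{1/2})}$\\
\cite{LTW07} & rectangle generator & $2^{-\Omega(N^{2/3})}$\\
\cite{GMRTV12} & rectangle generator & $2^{-N/\polylog N}$\\
This paper & pairwise independence & $2^{-\Omega(N)}$\\
\bottomrule
\end{tabular}
\caption{Amplification within $\NP$, starting from a balanced function that is $1/\poly(n)$-hard for size $2^{\Omega(n)}$. Here $\varepsilon>0$ is an arbitrary constant.}
\label{fig:comparison}
\end{figure}

\paragraph{Other settings.} Trevisan~\cite{Tre05} amplifies hardness within $\NP$ against uniform algorithms. Dikstein, Hopkins, Impagliazzo and Pitassi~\cite{DHIP26} recently obtained polynomial-time amplification with input length $(1+o(1))n$ for advantage $2^{-o(\sqrt n)}$. Their new function is computed by a Turing reduction, so their result applies to classes such as $\NP\cap\mathsf{coNP}$ and $\mathsf{P}^{\NP}$, but is not known to apply to $\NP$.

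\paragraph{Ideas that we reuse.} The hard-core reduction and the recursive majorities are from~\cite{OD04,HVV06}. Masking the points with a Nisan--Wigderson design is from~\cite{IW97,HVV06}, and drawing the design at random from the seed appears in Gutfreund and Viola~\cite{GV04}. The connection between samplers and extractors is due to Zuckerman~\cite{Zuc97}. The observation that a read-once formula becomes easy to fool when its clauses have small total variance drives the generator of~\cite{GMRTV12}, and our treatment of the outer OR is a simple instance of it. The new ingredient is the calibrated term of Section~\ref{sec:terms}.

\subsection{Technical Overview}

\paragraph{Two moments suffice.} Replace $f$ by its coin-tossing model. For a fixed $\sigma$, let $q_y$ be the probability over the coins that term $y$ accepts. The OR rejects with probability $\prod_y(1-q_y)$. A rectangle generator would preserve the expectation of this product for arbitrary factors, but we need much less. The product is close to $\exp(-\sum_y q_y)$ when $\sum_y q_y^2$ is small. Suppose that $\E q_y\approx\lambda/2$ and $\E q_y^2=O(\lambda^{3/2})$ for a known $\lambda=2^{-\Theta(n)}$, and take about $2\ln 2/\lambda$ terms. If the terms are pairwise independent, then $\sum_y q_y$ is within about $\lambda^{1/4}$ of $\ln2$, and the OR is almost unbiased. So it remains to describe one term with $O(n)$ bits.

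\paragraph{The difficulty is the mean.} A natural term is the AND of $\Theta(n)$ values of $f$. Its mean must be known up to a relative error of $2^{-\Omega(n)}$, since any error reappears as a bias of $f'$. An expander walk has a short seed, but its error is much larger and depends on $f$. Asking for a generator that removes this error leads back to the problem of fooling rectangles.

\paragraph{Calibration.} We change the term instead. Sample a pool of $B=\poly(n)$ points, let $K$ be the number of them on which $f$ is $1$, and take the AND of $r$ random members of the pool. It accepts with probability $(K/B)^r$. A sampler with an $O(n)$-bit seed confines $K$ to a narrow window around $B/2$, except with probability $2^{-\Omega(n)}$. We know nothing else about the distribution of $K$, apart from its mean, which is exactly $B/2$. This is not enough to determine $\E(K/B)^r$, but it determines the expectation of every affine function of $K$.

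We therefore add the test $t<\psi(K)$, where $t$ is a random threshold and $\psi(K)$ is proportional to $(K-\theta)/K^r$. The term now accepts with probability proportional to $K-\theta$. If the window is narrow and $\theta$ is its left end, then $K-\theta$ grows faster than $K^r$ in relative terms, so $\psi$ is increasing on the window. The new test is thus monotone, and an $\NP$ verifier can check it because the pool has polynomial size. Adding a test can only decrease the second moment.

\paragraph{Mild hardness.} In the actual construction each member of the pool is a \emph{block} of $\poly(n)$ points, evaluated by an AND of about $\log n$ recursive majorities. The majorities turn a noise rate of $1/\poly(n)$ into a constant. The AND lets us use only $r=O(n/\log n)$ blocks, which can be chosen independently with $O(n)$ bits. We calibrate against the number of ones among all the points of the pool, since this is the statistic whose mean we know. As a result, a block has to be fooled only to error $1/\poly(n)$. This takes a generator for space $O(\log n)$, whose seed of $O(\log^2 n)$ bits is negligible here.

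\section{Preliminaries}

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$, and $\log$ is the binary logarithm. The expression $[P]$ for a condition $P$ is its indicator. Bold letters denote random objects, and the expectation of a function on $\zo^n$ is over a uniform input. We write $u=v\pm\varepsilon$ for $|u-v|\le\varepsilon$.

\paragraph{Model of Computation.} Circuits have fan-in two. A Boolean function on $\zo^*$ is in $\NP$ if the set of its one-inputs is. A \emph{pairwise independent hash function} from $\zo^u$ to $\zo^v$ is an affine map over $\mathbb F_2$ with a uniform Toeplitz matrix and a uniform offset. It is described by $O(u+v)$ uniform bits, and its values at any two distinct inputs are uniform and independent.

\medskip
The next definition describes the coin-tossing model of a hard function.

\begin{definition}
A function $p:\zo^n\to[0,1]$ is \emph{$\delta$-soft} if $\E p=1/2$ and $\E(2p-1)^2\le1-\delta/2$. A \emph{sample of $p$} at a list of points $(x_\alpha)_\alpha$ is a list of independent bits $(\bZ_\alpha)_\alpha$ with $\Pr[\bZ_\alpha=1]=p(x_\alpha)$. The bits are independent even if some points coincide.
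\end{definition}

We realize a sample as $\bZ_\alpha=[\bU_\alpha<p(x_\alpha)]$, where the $\bU_\alpha$ are independent and uniform in $[0,1]$. The following form of Impagliazzo's hard-core lemma is derived in Appendix~\ref{app:hardcore}.

\begin{lemma}\label{lem:model}
There is a constant $c_0>0$ with the following property. Let $f:\zo^n\to\zo$ be $\delta$-hard for size $s$ and have bias at most $\xi$, where $0<\xi\le\delta/8$ and $c_0\xi^2\delta^2s\ge1$. Then there is a $\delta$-soft function $p$ such that $|\E[D\cdot(f-p)]|\le2\xi$ for every circuit $D:\zo^n\to\zo$ of size at most $c_0\xi^2\delta^2s$.
\end{lemma}

We use HashPRG with branching factor two. Nisan's generator~\cite{Nis92} would serve equally well.

\begin{theorem}[{\cite[Section 3]{KPTW23}}]\label{thm:prg}
There is a constant $c_1>0$ such that, for all positive integers $w$ and $u\le c_1w$, there is a generator that maps $O(uw)$ bits to $2^u$ blocks of $w$ bits, with each block computable in time $\poly(w)$. For every finite state machine over the alphabet $\zo^w$ with at most $2^{c_1w}$ states, the acceptance probabilities on the generator's output and on uniform blocks differ by $O(2^{-c_1w})$.
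\end{theorem}

Finally, we need a sampler that allows a different test at each position. Appendix~\ref{app:sampler} derives it from a strong extractor.

\begin{lemma}\label{lem:sampler}
Let $L=O(n)$ and $1/\poly(n)\le\eta<1$. There are a power of two $B$ with $10n/\eta^2\le B\le\poly(n)$ and a polynomial-time map $\Samp:\zo^{O(n)}\to(\zo^L)^B$ such that, for uniform $\bomega$:
\begin{enumerate}
\item each $\Samp(\bomega)_j$ is uniform in $\zo^L$;
\item for all functions $F_1,\dots,F_B:\zo^L\to[0,1]$,
\[
 \Pr\Bigl[\,\Bigl|\frac1B\sum_{j=1}^B\bigl(F_j(\Samp(\bomega)_j)-\E F_j\bigr)\Bigr|>\eta\Bigr]\le2^{-10n}.
\]
\end{enumerate}
\end{lemma}

\section{Calibrated Terms}\label{sec:terms}

From now on, $c\ge1$ is a fixed integer, $\delta=n^{-c}$, and $n$ is sufficiently large. The integer $\ell$ satisfies $C\log n\le\ell\le n$. All polynomial bounds and hidden constants below depend only on $c$. The constant $C=C(c)$ is large enough that $2^\ell$ exceeds each of the finitely many polynomials in $n$ with which we compare it. For Theorem~\ref{thm:main} we will take $\ell=\Theta(n)$.

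\subsection{Term Construction}

Set
\begin{gather*}
 m=\lceil\log n\rceil,\qquad \nu=2^{-(m+1)},\qquad r=\Bigl\lceil\frac{5\ell}{m+1}\Bigr\rceil,\qquad \lambda=\nu^r,\\
 d=\lceil\log_{17/16}(2/\delta)\rceil,\qquad a=m3^d,\qquad \eta=\frac{\nu^2}{ra}.
\end{gather*}
Then $a$, $r$, $1/\nu$ and $1/\eta$ are at most $\poly(n)$, and
\begin{equation}\label{eq:lambda}
 2^{-6n}\le2^{-6\ell}\le\lambda\le2^{-5\ell}.
\end{equation}

\paragraph{Blocks.} Let $\varphi:\zo^a\to\zo$ be the AND of $m$ functions on disjoint, consecutive groups of $3^d$ inputs, each a complete ternary tree of majority gates of depth $d$.

The points of a block come from a generator $\Blk$. Its seed consists of a pairwise independent hash function $\bh:\zo^w\to\zo^n$ and an independent seed for Theorem~\ref{thm:prg} with $u=\lceil\log a\rceil$. The value $w=O(\log n)$ is fixed in the proof of Lemma~\ref{lem:block}. If $\bY_1,\dots,\bY_a$ are the first $a$ blocks produced from the second seed, then $\Blk$ outputs $(\bh(\bY_1),\dots,\bh(\bY_a))$. Each output point is uniform in $\zo^n$, and the seed length is $L=O(n+\log^2n)=O(n)$.

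\paragraph{The threshold.} Let $B$ and $\Samp$ be given by Lemma~\ref{lem:sampler} for this $L$ and $\eta$. View a string $z\in\zo^{B\times a}$ as $B$ blocks $z_1,\dots,z_B$, and define
\[
 K(z)=\sum_{j=1}^B\sum_{i=1}^a z_{j,i},\qquad M(z)=\sum_{j=1}^B\varphi(z_j).
\]
Put $M_0=\nu B$, $W=M_0/(4r)$ and $\theta=aB/2-W$. Note that $M_0\ge r$, since $B\ge1/\eta$. Define $\psi:\zo^{B\times a}\to[0,1]$ by
\[
 \psi(z)=\begin{cases}
 0 & \text{if }K(z)<\theta,\\[1mm]
 \dfrac{K(z)-\theta}{2W}\left(\dfrac{M_0}{\max(M(z),M_0)}\right)^{r} & \text{if }\theta\le K(z)\le\theta+2W,\\[3mm]
 1 & \text{if }K(z)>\theta+2W.
 \end{cases}
\]

\paragraph{Terms.} A \emph{term description} is a tuple $\tau=(\omega,j_1,\dots,j_r,t)$. Here $\omega$ is a seed for $\Samp$, each $j_i$ lies in $[B]$, and $t$ is a multiple of $2^{-10n}$ in $[0,1)$. Since $r\log B=O(\ell)$, a description is a string of $O(n)$ bits. It defines the Boolean function
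\[
 T_\tau(z)=\varphi(z_{j_1})\wedge\dots\wedge\varphi(z_{j_r})\wedge[\,t<\psi(z)\,].
\]
Given a list of \emph{shifts} $v\in(\zo^n)^{B\times a}$, it also defines the points
\[
 x_{j,i}(\tau,v)=\Blk(\Samp(\omega)_j)_i\oplus v_{j,i}\qquad(j\in[B],\ i\in[a]).
\]
The points and the value $T_\tau(z)$ are computable in time $\poly(n)$, using exact rational arithmetic for $\psi$. The shifts will be needed in Section~\ref{sec:amp}. The main property of the construction is the following.

\begin{lemma}\label{lem:term}
Every $T_\tau$ is monotone. Moreover, fix a $\delta$-soft function $p$ and shifts $v$. Let $q(\tau)$ be the probability that $T_\tau$ accepts a sample of $p$ at the points $x_{j,i}(\tau,v)$. Then, for uniform $\btau$,
\[
 \E q(\btau)=\lambda/2\pm\lambda^{3/2}\qquad\text{and}\qquad \E q(\btau)^2\le2\lambda^{3/2}.
\]
\end{lemma}

\subsection{Term Analysis}

We first check monotonicity. The window was chosen narrow enough for this purpose.

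\begin{lemma}\label{lem:monotone}
The function $\psi$ is nondecreasing in each input bit.
\end{lemma}
\begin{proof}
Let $z'$ be obtained from $z$ by changing one bit from $0$ to $1$. Then $K(z')=K(z)+1$ and $M(z')\le M(z)+1$. If $K(z)\le\theta$, then $\psi(z)=0$. If $K(z')>\theta+2W$, then $\psi(z')=1$. In the remaining case both values are given by the middle formula, and $0<K(z)-\theta\le2W$. Hence
\[
 \frac{\psi(z')}{\psi(z)}\ge\Bigl(1+\frac1{2W}\Bigr)\Bigl(1+\frac1{M_0}\Bigr)^{-r}.
\]
Since $r\le M_0$, we have $(1+1/M_0)^r\le e^{r/M_0}\le1+2r/M_0=1+1/(2W)$. The ratio is therefore at least $1$.
\end{proof}

Next we analyze a single block, for which polynomially small error is enough.

\begin{lemma}\label{lem:block}
Fix a $\delta$-soft function $p$ and $v_1,\dots,v_a\in\zo^n$. Draw the points $\bx_i=\bh(\bY_i)\oplus v_i$ using a uniform seed for $\Blk$. Given these points, let $\bZ$ and $\bZ'$ be two independent samples of $p$ at them. Then
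\[
 \Pr[\varphi(\bZ)=1]\ge2\nu-\eta\qquad\text{and}\qquad
 \Pr[\varphi(\bZ)=\varphi(\bZ')=1]\le(2\nu)^{5/3}+\eta.
\]
\end{lemma}
\begin{proof}
Consider first the ideal case, in which the points are uniform and independent. The pairs $(\bZ_i,\bZ_i')$ are then independent. Each consists of two unbiased bits whose correlation is
\[
 \E(-1)^{\bZ_i+\bZ_i'}=\E(2p-1)^2\in[0,1-\delta/2].
\]
Applying majority to three independent such pairs with correlation $\rho$ gives a pair of unbiased bits with correlation $\rho'=(3\rho+\rho^3)/4$. This follows from the expansion $(b_1+b_2+b_3-b_1b_2b_3)/2$ of majority on $\pm1$ inputs. We have $0\le\rho'\le\rho$ and
\[
 1-\rho'=(1-\rho)\,\frac{4+\rho+\rho^2}{4}.
\]
So $1-\rho$ grows by a factor of at least $17/16$ at each level at which $\rho\ge1/4$. As $(\delta/2)(17/16)^d\ge1$, the correlation after $d$ levels is at most $1/4$. The two outputs of a majority tree are then both $1$ with probability at most $5/16\le2^{-5/3}$. In the ideal case, the two probabilities in the lemma are therefore exactly $2^{-m}=2\nu$ and at most $(2\nu)^{5/3}$, respectively.

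We move to the actual points in two steps. First let $\bx_i=\bh(\bY_i)\oplus v_i$ with uniform and independent $\bY_i$. Given $\bh$, the pairs $(\bZ_i,\bZ_i')$ are still independent. The conditional probability of each of the four values of a pair is an average of $2^w$ pairwise independent variables in $[0,1]$, and its mean is the ideal probability. Its expected deviation from that mean is at most $2^{-w/2}/2$. The law of one pair is thus at expected total variation distance at most $2^{-w/2}$ from the ideal law. Over all $a$ pairs, the two probabilities change by at most $a2^{-w/2}$.

Now replace the uniform $\bY_i$ by the output of the generator. Fix $\bh$ and the uniform real numbers that realize the two samples. A finite state machine can then compute $\varphi(\bZ)$ and $\varphi(\bZ')$ in one pass over $\bY_1,\dots,\bY_a$. It stores the position in the input. For each of the two samples, it also stores the running AND and the number of ones among the completed children of each of the $d$ open majority gates. This takes at most $4(a+1)9^d=\poly(n)$ states. By Theorem~\ref{thm:prg}, the probabilities change by $O(2^{-c_1w})$, provided $w$ is a large enough multiple of $\log n$. We fix $w=O(\log n)$ so that the errors of the two steps sum to at most $\eta$.
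\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:term}]
Monotonicity follows from Lemma~\ref{lem:monotone} and the monotonicity of $\varphi$.

Draw $\bomega$ uniformly, which determines the points. Given the points, let $\bZ,\bZ'\in\zo^{B\times a}$ be two independent samples of $p$. Write $K=K(\bZ)$, $M=M(\bZ)$ and $M_2=\sum_j\varphi(\bZ_j)\varphi(\bZ'_j)$. Every point is uniform and $\E p=1/2$, so
\begin{equation}\label{eq:exact}
 \E K=aB/2 .
\end{equation}

Each of $K/(aB)$, $M/B$ and $M_2/B$ is an average of $B$ variables in $[0,1]$, one for each block. Given $\bomega$, these variables are independent, and the conditional mean of the $j$th has the form $F_j(\Samp(\bomega)_j)$ for a fixed function $F_j$. By Hoeffding's inequality, the average is within $\eta$ of its conditional mean except with probability $2e^{-2\eta^2B}\le2^{-10n}$. By Lemma~\ref{lem:sampler}, the conditional mean is within $\eta$ of the average of the $\E F_j$ except with probability $2^{-10n}$. For the first statistic $\E F_j=1/2$, and for the other two Lemma~\ref{lem:block} bounds $\E F_j$. Hence, except with probability $6\cdot2^{-10n}$, the following all hold:
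\begin{align*}
 |K-aB/2|&\le2\eta aB\le W,\\
 M/B&\ge2\nu-3\eta\ge\nu,\\
 M_2/B&\le(2\nu)^{5/3}+3\eta\le\nu^{3/2}.
\end{align*}
The last inequality in each line uses $\eta=\nu^2/(ra)$ and the fact that $\nu\to0$ as $n$ grows. Call this event $\mathcal G$.

For the first moment, condition on $\bomega$ and $\bZ$. The indices $j_1,\dots,j_r$ and the threshold $t$ are uniform and independent, so the term accepts with probability
\[
 (M/B)^r\,\psi(\bZ)\pm2^{-10n}.
\]
On $\mathcal G$ we have $\theta\le K\le\theta+2W$ and $M\ge M_0$. The powers of $M$ then cancel:
\[
 (M/B)^r\,\psi(\bZ)=\Bigl(\frac{M_0}{B}\Bigr)^r\frac{K-\theta}{2W}=\lambda\,\frac{K-\theta}{2W}.
\]
Let $\Lambda=\lambda(K-\theta)/(2W)$, defined by this formula also outside $\mathcal G$. By~\eqref{eq:exact}, $\E\Lambda=\lambda/2$. We always have $|\Lambda|\le aB/(4W)+1/2\le\poly(n)$. Therefore
\[
 |\E q(\btau)-\lambda/2|\le2^{-10n}+6\cdot2^{-10n}\poly(n)\le2^{-9n}\le\lambda^{3/2},
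\]
where the last step uses~\eqref{eq:lambda}.

For the second moment, $\E q(\btau)^2$ is the probability that $T_{\btau}$ accepts both $\bZ$ and $\bZ'$. This requires each of the $r$ chosen blocks to be counted in $M_2$. Thus
\[
 \E q(\btau)^2\le\E(M_2/B)^r\le\nu^{3r/2}+6\cdot2^{-10n}\le2\lambda^{3/2}.\qedhere
\]
\end{proof}

\section{Derandomizing the OR with Pairwise Independence}\label{sec:or}

Let $k$ be an integer with $|k-2\ln2/\lambda|\le1$. Such an integer can be computed in time $\poly(n)$, and $k\le2/\lambda$. Let
\[
 I=[k]\times[B]\times[a]
\]
be the set of \emph{positions}, so that $|I|\le2^{6\ell+1}\poly(n)\le2^{7\ell}$. For a map $g$ from $[k]$ to term descriptions and a string $z\in\zo^I$, define
\[
 \Phi_g(z)=\bigvee_{y=1}^k T_{g(y)}\bigl((z_{y,j,i})_{j,i}\bigr).
\]
For each fixed $g$, the function $\Phi_g$ is monotone and has a circuit of size $k\poly(n)\le2^{7\ell}$. Given shifts $v=(v_\alpha)_{\alpha\in I}$, we assign to position $\alpha=(y,j,i)$ the point
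\begin{equation}\label{eq:points}
 x_\alpha=x_{j,i}\bigl(g(y),(v_{y,j',i'})_{j',i'}\bigr).
\end{equation}
This point is the exclusive-or of $v_\alpha$ with a string that depends only on $g$ and $\alpha$.

\begin{lemma}\label{lem:or}
Fix a $\delta$-soft function $p$ and shifts $v$. Let $P(g)$ be the probability that $\Phi_g$ rejects a sample of $p$ at the points~\eqref{eq:points}. If $\bg$ is a pairwise independent hash function, then
\[
 \E|P(\bg)-1/2|\le7\lambda^{1/4}.
\]
\end{lemma}
\begin{proof}
Let $q_y$ be the probability, given $\bg$, that term $y$ accepts its part of the sample. Different terms read different positions, so $P(\bg)=\prod_y(1-q_y)$. Each $q_y$ is a function of $\bg(y)$ alone. Hence the $q_y$ are pairwise independent, and each satisfies the bounds of Lemma~\ref{lem:term}.

Put $S=\sum_yq_y$ and $V=\sum_yq_y^2$. Then
\[
 |\E S-\ln2|\le\lambda/2+k\lambda^{3/2}\le3\lambda^{1/2}
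 \qquad\text{and}\qquad
 \Var S\le\E V\le4\lambda^{1/2}.
\]
For $q\in[0,1]$, the numbers $1-q$ and $e^{-q}$ lie in $[0,1]$ and differ by at most $q^2/2$. Replacing one factor at a time gives $|P(\bg)-e^{-S}|\le V/2$. Since $S\ge0$, we also have $|e^{-S}-1/2|\le|S-\ln2|$. Therefore
\[
 \E|P(\bg)-1/2|\le\tfrac12\E V+|\E S-\ln2|+\sqrt{\Var S}\le5\lambda^{1/2}+2\lambda^{1/4}\le7\lambda^{1/4}.\qedhere
\]
\end{proof}

\section{Hardness Amplification within NP}\label{sec:amp}

\subsection{The Amplified Function}

It remains to choose the shifts so that a small circuit cannot distinguish the values of $f$ from a sample of its model. Let $Q$ be the smallest power of two greater than $n/\ell$. The input of the new function is a triple $\sigma=(g,\chi,R)$ consisting of:
\begin{itemize}
\item a pairwise independent hash function $g$ from $[k]$ to term descriptions;
\item a pairwise independent hash function $\chi:I\to[Q]^n$;
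\item a table of bits $R\in\zo^{n\times Q}$.
\end{itemize}
The three parts take $O(n)$, $O(\ell+n\log Q)$ and $nQ$ bits. The total length is $N=O(n^2/\ell)$, and the parts are independent for a uniform input. The shift at position $\alpha$ is
\[
 v_\alpha=\bigl(R_{1,\chi(\alpha)_1},\dots,R_{n,\chi(\alpha)_n}\bigr).
\]
With the points $x_\alpha$ given by~\eqref{eq:points}, define
\[
 f'(\sigma)=\Phi_g\bigl((f(x_\alpha))_{\alpha\in I}\bigr).
\]

\begin{theorem}\label{thm:formal}
For every integer $c\ge1$ there is a constant $C$ such that the following holds for all sufficiently large $n$ and all integers $\ell$ with $C\log n\le\ell\le n$. If $f:\zo^n\to\zo$ has bias at most $2^{-9\ell}$ and is $n^{-c}$-hard for size $2^{43\ell}$, then the function $f'$ on $O(n^2/\ell)$ bits is $(1/2-2^{-\ell})$-hard for size $2^\ell$. Moreover, given $n$, $\ell$ and a polynomial-time $\NP$ verifier for $f$, Algorithm~\ref{alg:verify} is an $\NP$ verifier for $f'$ that runs in time $\poly(n)$.
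\end{theorem}

\begin{algorithm}[ht]
\KwIn{$\sigma=(g,\chi,R)$; a witness consisting of an index $y\in[k]$, a string $z\in\zo^{B\times a}$, and a string $w_{j,i}$ for every $(j,i)$ with $z_{j,i}=1$}
$\tau\gets g(y)$\;
\For{every $(j,i)$ with $z_{j,i}=1$}{
 Compute the shift $v_{y,j,i}$ and the point $x_{y,j,i}$\;
 Reject unless the verifier for $f$ accepts $x_{y,j,i}$ with witness $w_{j,i}$\;
}
Accept if and only if $T_\tau(z)=1$\;
\caption{Verifying that $f'(\sigma)=1$}
\label{alg:verify}
\end{algorithm}

\subsection{Analysis of the Amplified Function}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Algorithm~\ref{alg:verify} examines at most $aB=\poly(n)$ points, so it runs in polynomial time. If $f'(\sigma)=1$, it accepts the witness that names an accepting term and certifies all the ones of $f$ in that term. Conversely, if it accepts, then $z_{j,i}\le f(x_{y,j,i})$ for all $j$ and $i$. Since $T_\tau$ is monotone, term $y$ accepts the true values, and $f'(\sigma)=1$.

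We turn to hardness. Apply Lemma~\ref{lem:model} with $\xi=2^{-9\ell}$ and $s=2^{43\ell}$. Since $c_0\xi^2\delta^2s=c_0\delta^22^{25\ell}\ge2^{24\ell}$, we obtain a $\delta$-soft function $p$ such that
\begin{equation}\label{eq:indist}
 |\E[D\cdot(f-p)]|\le2\xi\qquad\text{for every circuit $D$ of size at most }2^{24\ell}.
\end{equation}
Fix a circuit $A$ of size at most $2^\ell$. Let $\bsigma$ be uniform, let $\bg$ be its first part, and let $\bZ_\alpha=[\bU_\alpha<p(x_\alpha)]$ be a sample of $p$ at the points defined by $\bsigma$.

\paragraph{The model is unpredictable.} Given $\bsigma$, the value $A(\bsigma)$ is fixed, and it equals $\Phi_{\bg}(\bZ)$ with probability at most $1/2+|P(\bg)-1/2|$. The shifts are independent of $\bg$. Lemma~\ref{lem:or} and~\eqref{eq:lambda} therefore give
\begin{equation}\label{eq:ideal}
 \Pr[A(\bsigma)=\Phi_{\bg}(\bZ)]\le1/2+7\cdot2^{-5\ell/4}.
\end{equation}

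\paragraph{The shifts have small overlaps.} Call $\chi$ \emph{good} if, for all distinct $\alpha,\alpha'\in I$, the strings $\chi(\alpha)$ and $\chi(\alpha')$ agree in fewer than $16\ell$ coordinates. For one pair, these strings are uniform and independent, so the condition fails with probability at most
\[
 \binom{n}{16\ell}Q^{-16\ell}\le\Bigl(\frac{en}{16\ell Q}\Bigr)^{16\ell}\le\Bigl(\frac e{16}\Bigr)^{16\ell}\le2^{-32\ell}.
\]
There are at most $2^{14\ell}$ pairs, so $\chi$ is good except with probability $2^{-18\ell}$.

\paragraph{The hybrid argument.} Fix $g$ and a good $\chi$. Order the positions, and replace $f(x_\alpha)$ by $\bZ_\alpha$ in the input of $\Phi_g$, one position at a time. We bound the change, in one step, of the probability that $A(\bsigma)$ equals the output of $\Phi_g$.

For the step at $\alpha$, condition on all $\bU_{\alpha'}$ with $\alpha'\ne\alpha$. Also condition on all entries of $R$ other than the $n$ entries that form $v_\alpha$. The point $x=x_\alpha$ is uniform in $\zo^n$, and each unfixed entry of $R$ is a bit of $x$ or its negation. Since $\chi$ is good, every other point $x_{\alpha'}$ depends on fewer than $16\ell$ bits of $x$. So does the bit at position $\alpha'$, whether it is currently $f(x_{\alpha'})$ or $\bZ_{\alpha'}$. This bit can therefore be computed from $x$ by a circuit of size $O(2^{16\ell})$.

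For $b\in\zo$, let $D_b(x)$ indicate that $A$ agrees with $\Phi_g$ when position $\alpha$ holds $b$ and the other positions hold their current bits. The function $D_b$ has a circuit of size at most
\[
 2^\ell+O(n)+|I|\cdot O(2^{16\ell})+2^{7\ell}\le2^{24\ell}.
\]
The conditional agreement probability is $\E[D_0+(D_1-D_0)f]$ before the step and $\E[D_0+(D_1-D_0)p]$ after it. By~\eqref{eq:indist}, these differ by at most $4\xi$. The bound holds for every value of the conditioning. Over all the steps, the agreement probability changes by at most $4\xi|I|\le4\cdot2^{-2\ell}$.

Averaging over $g$ and $\chi$ and using~\eqref{eq:ideal}, we conclude that
\[
 \Pr[A(\bsigma)=f'(\bsigma)]\le\frac12+7\cdot2^{-5\ell/4}+4\cdot2^{-2\ell}+2^{-18\ell}\le\frac12+2^{-\ell}.\qedhere
\]
\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second statement implies the first, because the two constant circuits bound the bias.

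For the converse, choose an integer $c$ and a rational $\beta\in(0,1]$ such that, for all large $n$, the given function has bias at most $2^{-\beta n}$ and is $n^{-c}$-hard for size $2^{\beta n}$. Apply Theorem~\ref{thm:formal} with $\ell=\lfloor\beta n/43\rfloor$. The resulting function has at most $C'n$ input bits for some integer constant $C'$.

On inputs of length $N$, use this function for $n=\lfloor N/C'\rfloor$ and ignore the surplus bits. This defines a function in $\NP$. Surplus bits do not help a circuit, since they can be fixed to their best value. As $\ell=\Omega(N)$, the function is $(1/2-2^{-\Omega(N)})$-hard for size $2^{\Omega(N)}$.
\end{proof}

\begin{corollary}\label{cor:advice}
If some $f\in\NP$, of arbitrary bias, is $1/\poly(n)$-hard for size $2^{\Omega(n)}$, then some function in $\NP/O(n)$ is $(1/2-2^{-\Omega(n)})$-hard for size $2^{\Omega(n)}$.
\end{corollary}
\begin{proof}
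Take as advice the number $Z$ of $n$-bit inputs on which $f$ is $0$. Identify $\zo^n$ with $\{0,\dots,2^n-1\}$, and put $f^+(0,x)=f(x)$ and $f^+(1,x)=[x<Z]$. This function is balanced and, given $Z$, has an $\NP$ verifier. If $f$ is $\delta$-hard for size $s$, then $f^+$ is $\delta/2$-hard for size $s$. Apply the preceding proof to $f^+$.
\end{proof}

\subsection{Comparison with the Use of Generators in Earlier Work}

The constructions of~\cite{HVV06,LTW07,GMRTV12} fix the combining function and then look for points that fool it. Our points need not fool even the AND inside one term to exponential precision. The term corrects its own acceptance probability after reading the whole pool. A pseudorandom generator does not see the values of its test and cannot make such a correction, so our result does not give a new generator for combinatorial rectangles.

The only part of our input that can be longer than $O(n)$ bits is the design $(\chi,R)$. For hardness $s=2^{o(n)}$ it has superlinear length, and we do not obtain a linear input length in that range.

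\appendix

\section{Impagliazzo's Hard-core Lemma}\label{app:hardcore}

We use the version of the lemma for measures.

\begin{theorem}[\cite{Imp95}]\label{thm:hardcore}
There is a constant $c_0>0$ with the following property. If $f:\zo^n\to\zo$ is $\delta$-hard for size $s$ and $0<\xi<1$, then there is a function $\mu:\zo^n\to[0,1]$ with $\E\mu\ge\delta$ such that
\[
 |\E[\mu\cdot(-1)^{D+f}]|\le\xi\E\mu
\]
for every circuit $D$ of size at most $c_0\xi^2\delta^2s$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Take $\mu$ from Theorem~\ref{thm:hardcore}. Write $\mu_b=\E[\mu\cdot[f=b]]$ and $\zeta=\E f-1/2$. A constant circuit shows that $|\mu_1-\mu_0|\le\xi$. Hence $\mu_0,\mu_1\ge(\delta-\xi)/2\ge3\xi$ and $|\mu_1-\mu_0-2\zeta|\le3\xi$.

We can therefore scale $\mu$ down on one of the sets $f^{-1}(0)$ and $f^{-1}(1)$ so that $\mu_1-\mu_0=2\zeta$, while lowering $\E\mu$ by at most $3\xi$. After this change, $\E\mu\ge\delta/2$, and $|\E[\mu\cdot(-1)^{D+f}]|\le4\xi$ for every circuit $D$ within the size bound.

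Set $p=f+\mu\cdot(1/2-f)$, which takes values in $[0,1]$. Then $\E p=\E f+(\mu_0-\mu_1)/2=1/2$. Since $2p-1=(2f-1)(1-\mu)$, we have $\E(2p-1)^2\le\E(1-\mu)\le1-\delta/2$. So $p$ is $\delta$-soft. Finally,
\[
 D\cdot(f-p)=\tfrac14\,\mu\cdot(-1)^{D+f}-\tfrac14\,\mu\cdot(-1)^f,
\]
and each of the two terms on the right has expectation at most $\xi$ in absolute value.
\end{proof}

\section{Sampling with a Strong Extractor}\label{app:sampler}

We use the extractor of Guruswami, Umans and Vadhan in its strong form. A general transformation from extractors to strong extractors is given in~\cite{RSW06}.

\begin{theorem}[\cite{GUV09}]\label{thm:ext}
For all positive integers $L$ and $n'\ge2L$ and every $\eta\in(0,1)$, there is a polynomial-time function $\Ext:\zo^{n'}\times[B]\to\zo^L$, where $B=\poly(n'/\eta)$ is a power of two, with the following property. If $\bx$ has min-entropy at least $2L$, and $\mathbf j$ is uniform in $[B]$ and independent of $\bx$, then $(\mathbf j,\Ext(\bx,\mathbf j))$ is within total variation distance $\eta$ of uniform.
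\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Apply Theorem~\ref{thm:ext} with $n'=2L+10n+1$. Appending unused bits to the second argument preserves the guarantee, so we may assume $B\ge10n/\eta^2$. Let $\omega=(x,u)\in\zo^{n'}\times\zo^L$ and define
\[
 \Samp(\omega)_j=\Ext(x,j)\oplus u.
\]
The first property holds because $u$ is uniform.

For the second property, fix $u$. The function $(j,y)\mapsto F_j(y\oplus u)$ takes values in $[0,1]$ and has mean $\frac1B\sum_j\E F_j$. Fewer than $2^{2L}$ strings $x$ can make the sample average exceed this mean by more than $\eta$, since otherwise the uniform distribution on these strings would contradict Theorem~\ref{thm:ext}. The same holds for deviations below the mean. The failure probability is therefore at most $2\cdot2^{2L-n'}=2^{-10n}$.
\end{proof}

\end{document}
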